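\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\su}{s}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The growth of surgery numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how surgery numbers and contact surgery numbers grow when the genus of a fibration, an open book or a Heegaard splitting is fixed and the gluing map varies.

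In the first part, we show that for almost every $3$-manifold that fibers with genus $g\geq2$ the surgery number of the $m$-fold cyclic cover grows linearly in $m$, although the rank and the Heegaard genus stay bounded. The same holds for the contact surgery numbers of the cyclic branched covers of almost every open book. In particular, there are Stein fillable hyperbolic homology spheres with a fixed page whose contact surgery numbers are asymptotically proportional to their volumes.

In the second part, we show that random $3$-manifolds themselves have unexpectedly short surgery descriptions. A random gluing map of length $n$ gives a manifold of volume about $n$, but $O(n/\log n)$ surgeries suffice to produce it.

The lower bounds come from a quasimorphism on the mapping class group that constrains the intersection form of every simply connected smooth filling.
\end{abstract}

\maketitle

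\section{Introduction}

By the theorem of Lickorish and Wallace, every closed oriented $3$-manifold $M$ is the result of Dehn surgery on a link in $S^3$. Following Auckly~\cite{Au97}, we call the least number of components of such a link the \textbf{surgery number} $\su(M)$. We write $\su_\Z(M)$ if only integer coefficients are allowed. Ding and Geiges~\cite{DG04} proved the corresponding existence theorem for contact manifolds. This led Etnyre, Kegel and Onaran to the \textbf{contact surgery numbers} $\cs(M,\xi)$ and $\cs_{\pm1}(M,\xi)$, which count the components of a smallest Legendrian surgery diagram with nonzero rational contact coefficients, respectively with contact coefficients $\pm1$. They showed that the contact and the smooth invariants stay close.

\begin{thm}[Etnyre--Kegel--Onaran~\cite{EKO}]\label{thm:EKO}
Every contact $3$-manifold satisfies
\[
\su(M)\leq\cs(M,\xi)\leq\su(M)+3\quad\text{and}\quad \su_\Z(M)\leq\cs_{\pm1}(M,\xi)\leq\su_\Z(M)+3 .
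\]
\end{thm}

The main difficulty with all these invariants is to bound them from below. The classical bounds, the rank of $H_1(M)$ and the weight of $\pi_1(M)$, never exceed the Heegaard genus. Gauge theory~\cite{Au97} and Heegaard Floer homology~\cite{HKL16} gave irreducible homology spheres with $\su\geq2$. Only recently did Daemi, Liu and Miller Eismeier prove that the surgery number of homology spheres is unbounded. They use Fr{\o}yshov's invariant $q_3$ from mod $2$ instanton homology~\cite{Fr}. The following is a special case of their Theorem~2, in which $P$ denotes the Poincar\'e homology sphere with their orientation.

\begin{thm}[Daemi--Liu--Miller Eismeier~\cite{DLME}]\label{thm:DLME}
The integer valued invariant $q_3$ of oriented integer homology spheres satisfies $q_3(-Y)=-q_3(Y)$ and $q_3(Y\#P)=q_3(Y)+1$. If $W$ is a cobordism from $Y$ to $Y'$ and $H_1(W;\Z)$ has no $2$-torsion, then
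\[
-b^+(W)\leq q_3(Y')-q_3(Y)\leq b^-(W).
\]
\end{thm}

They deduce that $\su(\#_nP)=n$ and construct hyperbolic examples with the same surgery number. Now that large values are known to occur, one can ask how fast surgery numbers grow in the standard families of $3$-manifold topology. In this paper we treat two such families, towers of cyclic covers and random manifolds. Theorem~\ref{thm:DLME} is the only input from gauge theory.

We write $\Gamma_g$ for the mapping class group of the closed oriented surface of genus $g$. An element $\phi\in\Gamma_g$ has a mapping torus $T_\phi$, and it determines a manifold $Y_\phi$ glued from two handlebodies. If $\Sigma$ is a surface with boundary, an element $\phi\in\Mod(\Sigma)$ determines an open book and hence a contact manifold $(M_\phi,\xi_\phi)$. Note that $T_{\phi^m}$ is the $m$-fold cyclic cover of $T_\phi$ and that $M_{\phi^m}$ is the $m$-fold cyclic cover of $M_\phi$ branched along the binding.

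\begin{defi}
The \textbf{stable surgery number} of $\phi\in\Gamma_g$, respectively of $\phi\in\Mod(\Sigma)$, is
\[
\su_\infty(\phi)=\lim_{m\to\infty}\frac{\su(T_{\phi^m})}{m},\qquad\text{respectively}\qquad
\su_\infty(\phi)=\lim_{m\to\infty}\frac{\cs(M_{\phi^m},\xi_{\phi^m})}{m}.
\]
\end{defi}

These limits exist by Proposition~\ref{prop:limit}. In both towers the Heegaard genus is bounded, so the classical lower bounds say nothing about $\su_\infty$.

\subsection{Cyclic covers}
We measure genericity as Dunfield and Thurston do~\cite{DT06}. A probability measure $\mu$ on a group $G$ is \textbf{admissible} if it is invariant under inversion and its support is a finite generating set. The \textbf{random walk} $w_n$ is the product of the first $n$ terms of a sequence of independent $\mu$-distributed elements. Our first main result says that linear growth is the rule.

\begin{thm}\label{thm:generic}
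Let $g\geq2$ and let $G$ be $\Gamma_g$, or $\Mod(\Sigma)$ for a surface $\Sigma$ of genus $g$. Let $w_n$ be the random walk of an admissible measure on $G$. For every $\varepsilon>0$ there is a $\delta>0$ such that
\[
\Prob\big(\su_\infty(w_n)\geq\delta\sqrt n\,\big)\geq1-\varepsilon
\]
for all large $n$. In particular, with probability tending to one, the surgery numbers of the cyclic covers of $T_{w_n}$, respectively the contact surgery numbers of the cyclic branched covers of $(M_{w_n},\xi_{w_n})$, grow linearly in the degree.
\end{thm}

Some exceptions are unavoidable: if $\phi$ is conjugate to $\phi^{-1}$, the surgery numbers in the tower are bounded (Remark~\ref{rem:achiral}). On the other hand, linear growth persists under strong homological and symplectic restrictions, and it occurs over every base.

\begin{thm}\label{thm:Stein}
Let $\Sigma$ have genus $g\geq2$ and one boundary component. There is a $\phi\in\Mod(\Sigma)$ such that $(M_{\phi^m},\xi_{\phi^m})$ is Stein fillable for all $m\geq1$, is a homology sphere for all $m$ prime to $6$, is hyperbolic for all large $m$, and satisfies
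\[
\lim_{m\to\infty}\frac{\cs(M_{\phi^m},\xi_{\phi^m})}{\vol(M_{\phi^m})}>0 .
\]
\end{thm}

\begin{thm}\label{thm:every}
Every closed oriented $3$-manifold has an open book whose monodromy has positive stable surgery number.
\end{thm}

We also determine which pages control the contact surgery number.

\begin{cor}\label{cor:pages}
The contact surgery number $\cs$ is bounded on the open books with page $\Sigma$ if and only if $\Sigma$ has genus at most one.
\end{cor}

\subsection{Random manifolds}
Lickorish's proof turns a word of length $n$ in Dehn twists into a surgery link with $n+O(1)$ components. By the results above, this is optimal up to a constant factor in the worst case. The volumes of $T_{w_n}$ and $Y_{w_n}$ grow linearly in $n$~\cite{Vi21}, so one might expect it to be optimal for random words as well. Our second main result shows that it is not.

\begin{thm}\label{thm:random}
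Let $G$ and $w_n$ be as in Theorem~\ref{thm:generic} and let $S$ be the support of the measure. Let $k_n$ denote $\su_\Z(T_{w_n})$ or $\su_\Z(Y_{w_n})$ if $G=\Gamma_g$, and $\cs_{\pm1}(M_{w_n},\xi_{w_n})$ if $G=\Mod(\Sigma)$. Then almost surely
\[
\limsup_{n\to\infty}\ \frac{k_n}{n/\log n}\leq 2g\log|S| .
\]
\end{thm}

Thus the ratio of surgery number to volume tends to zero for random mapping tori. Yet for almost any one of them, the ratio has a positive limit along the cyclic covers.

The proof of Theorem~\ref{thm:generic} also bounds $k_n$ from below by a multiple of $\sqrt n$ with probability close to one. We have not been able to close the gap.

\begin{ques}
What is the order of growth of $\su(Y_{w_n})$? Is it $\sqrt n$, or $n/\log n$, or something in between?
\end{ques}

\subsection{A quasimorphism}
The invariant $q_3$ is not known to be additive~\cite{DLME}, and we cannot compute it for a typical $Y_\phi$. We avoid both problems. We construct one gluing map with linear growth, and then use duality to obtain a function that is defined on all gluing maps. Recall that $f\colon G\to\R$ is a \textbf{homogeneous quasimorphism} of defect at most $D$ if $f(\phi^m)=mf(\phi)$ and $|f(\phi\psi)-f(\phi)-f(\psi)|\leq D$ for all $\phi,\psi\in G$ and $m\in\Z$.

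\begin{thm}\label{thm:quasi}
For every $g\geq2$ there is a homogeneous quasimorphism $f\colon\Gamma_g\to\R$ of defect at most $6g$ with the following properties.
\begin{itemize}
\item[(1)] For every $\phi$ and every compact simply connected smooth $4$-manifold $X$ with $\partial X=Y_\phi$ we have
\[
-b^+(X)-g\leq f(\phi)\leq b^-(X)+g .
\]
\item[(2)] For every $\phi$ we have $|f(\phi)|\leq\su_\infty(\phi)\leq\su(Y_\phi)+g$.
\item[(3)] The restriction of $f$ to the Torelli group is not zero.
\end{itemize}
\end{thm}

Auckly asked whether a connected sum of $m$ nontrivial homology spheres always has surgery number at least $m$~\cite[Problem~3.102(A)]{Ki97}. This is verified in~\cite{DLME} for sums of Brieskorn spheres $\Sigma(p,q,pqk-1)$. We do not settle the question, but we can verify it for all multiples of a generic homology sphere.

\begin{cor}\label{cor:Auckly}
Let $g\geq3$, choose $\iota\in\Gamma_g$ with $Y_\iota=S^3$, and let $w_n$ be the random walk of an admissible measure on the Torelli group. With probability tending to one, the homology sphere $Y=Y_{w_n\iota}$ satisfies $\su(\#_mY)\geq m$ for all $m\geq1$ simultaneously.
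\end{cor}

\subsection{Related work}
Several ingredients have close precedents. Our Cutting Lemma is the familiar cobordism of a Heegaard triple, read as a surgery; for open books compare~\cite{Ba12,BEV12}. Brandenbursky and K\k{e}dra~\cite{BK15} observed that braid closure is almost additive with values in the concordance group, and they bounded the $4$-genus by commutator length. Section~\ref{sec:moves} is a $3$-manifold analogue of their work. Definite cobordisms from $\#_nP$ are used in~\cite{DLME} to treat sums of Brieskorn spheres. Section~\ref{sec:quasi} is modeled on Bavard duality~\cite{Bav91}. The pairing of inverse subwords in Section~\ref{sec:random} is the device by which Calegari and Maher~\cite{CM15} bound the commutator length of random words. The central limit theorem that we use is due to Bj\"orklund and Hartnick~\cite{BH11}.

\section*{Conventions}
All manifolds are smooth and oriented. Unless stated otherwise, surfaces are compact and connected, and $3$-manifolds are closed and connected. We write $-M$ for $M$ with the opposite orientation; thus $\su(-M)=\su(M)$ and $\su_\Z(-M)=\su_\Z(M)$. Mapping classes preserve the orientation and fix the boundary pointwise. The numbers $b^\pm(X)$ are the maximal dimensions of positive and negative definite subspaces of $H_2(X;\R)$. For standard facts we refer to~\cite{FM12,GS99}.

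\section{Surgery moves}\label{sec:moves}

Let $d(M,N)$ be the least number of components of a link in $M$ on which some Dehn surgery yields $N$. Define $d_\Z(M,N)$ in the same way, using only integer surgeries. A surgery is undone by a surgery on the dual link, which is integral if the first one is. Moreover, any link in the surgered manifold can be pushed off the dual link. Hence $d\leq d_\Z$ are metrics, with $\su(M)=d(M,S^3)$ and $\su_\Z(M)=d_\Z(M,S^3)$. Both metrics satisfy
\begin{equation}\label{eq:sum}
d(M\#N,M'\#N')\leq d(M,M')+d(N,N').
\end{equation}
We use these facts without further mention.

Fix a closed surface $F$ of genus $g$. By a \textbf{handlebody on $F$} we mean a handlebody whose boundary is identified with $F$. It is determined by a complete system of meridians $c_1,\dots,c_g\subset F$. The group $\Gamma_g$ acts transitively on handlebodies on $F$ by acting on their meridians.

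\begin{lem}[Cutting Lemma]\label{lem:cut}
Let $F$ be embedded in $M$ and let $H$ be a handlebody on $F$ with meridians $c_1,\dots,c_g$. Surgery on $c_1,\dots,c_g$, with the framing given by $F$, has the following effect: $M$ is cut along $F$, a copy of $H$ is glued to each of the two new boundary components, and the two copies are joined by a connected sum tube.
\end{lem}

\begin{proof}
The surface $F$ meets the boundary of a tubular neighborhood of $c_i$ in two curves. After the surgery they bound meridian disks of the new solid torus. These disks cut the solid torus into two $2$-handles, one attached along $c_i$ to each side of $F$. So the new manifold arises by cutting $M$ along $F$, attaching $2$-handles along all $c_i$ on both sides, and gluing the two resulting boundary spheres together. Attaching these $2$-handles is the same as attaching $H$ with an open ball removed.
\end{proof}

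For handlebodies $H,H'$ on $F$ we put
\[
\langle H,H'\rangle=H\cup_{F\times0}\big(F\times[0,1]\big)\cup_{F\times1}H',
\]
oriented by the product orientation of $F\times[0,1]$. Then $\langle\phi H,\phi H'\rangle\cong\langle H,H'\rangle$ and $\langle H',H\rangle\cong-\langle H,H'\rangle$. We fix $H$ once and for all and define
\[
Y_\phi=\langle H,\phi H\rangle .
\]
In particular $Y_1=\#_gS^1\times S^2$ and $Y_{\phi^{-1}}=-Y_\phi$.

\begin{lem}[Product Lemma]\label{lem:product}
For all $\phi,\phi_1,\dots,\phi_m\in\Gamma_g$ we have
\begin{itemize}
\item[(1)] $d_\Z\big(Y_{\phi_1\cdots\phi_m},\,Y_{\phi_1}\#\cdots\#Y_{\phi_m}\big)\leq(m-1)g$,
\item[(2)] $\su_\Z(Y_1)\leq g$ and $\su_\Z(Y_\phi\#Y_{\phi^{-1}})\leq2g$.
\end{itemize}
\end{lem}

\begin{proof}
Put $H_k=\phi_1\cdots\phi_kH$ and write $Y_{\phi_1\cdots\phi_m}=H_0\cup(F\times[0,m])\cup H_m$. For $0<k<m$ apply the Cutting Lemma to $F\times k$ and the handlebody $H_k$. The result is the connected sum of the manifolds $\langle H_{k-1},H_k\rangle\cong Y_{\phi_k}$, which proves~(1). The manifold $Y_1$ is $0$-surgery on the unlink with $g$ components. Together with~(1) this gives~(2).
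\end{proof}

Next we compare the three models. If $\Sigma$ has genus $g$, capping off its boundary with disks gives a surjective homomorphism $\Mod(\Sigma)\to\Gamma_g$, which we denote by $\phi\mapsto\hat\phi$.

\begin{lem}\label{lem:models}
For $\phi\in\Gamma_g$ we have $|\su(T_\phi)-\su(Y_\phi)|\leq g+1$. If $\Sigma$ has genus $g$ and $r$ boundary components, then for $\phi\in\Mod(\Sigma)$ we have $|\su(M_\phi)-\su(Y_{\hat\phi})|\leq g+r+1$. The same inequalities hold for $\su_\Z$.
\end{lem}

\begin{proof}
The Cutting Lemma, applied to a fiber, turns $T_\phi$ into $\pm Y_\phi\#(S^1\times S^2)$ by $g$ integer surgeries. One more removes the summand $S^1\times S^2$. Surgery on the $r$ binding components of $M_\phi$ with the page framing yields $\pm T_{\hat\phi}$.
\end{proof}

\begin{prop}\label{prop:limit}
The limits defining $\su_\infty$ exist. For $\phi\in\Gamma_g$ we have
\[
\su_\infty(\phi)=\lim_{m\to\infty}\frac{\su(Y_{\phi^m})}{m}=\inf_{m\geq1}\frac{\su(Y_{\phi^m})+g}{m},
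\]
and for $\phi\in\Mod(\Sigma)$ we have $\su_\infty(\phi)=\su_\infty(\hat\phi)$.
\end{prop}

\begin{proof}
By the Product Lemma the sequence $\su(Y_{\phi^m})+g$ is subadditive, so Fekete's lemma gives the second equality. The other claims follow from Lemma~\ref{lem:models} and Theorem~\ref{thm:EKO}.
\end{proof}

\begin{rem}\label{rem:achiral}
Connected sum is commutative. So if $\phi$ is a product of $k\geq1$ commutators, the Product Lemma gives $\su_\Z(Y_\phi)\leq(4k-1)g+4kg<8kg$. If $\psi\phi\psi^{-1}=\phi^{-1}$, then $\phi^{2m}=\phi^m\psi\phi^{-m}\psi^{-1}$ is a single commutator. Hence $\su_\Z(Y_{\phi^m})$ and $\su_\Z(T_{\phi^m})$ are bounded independently of $m$.
\end{rem}

\section{An example of linear growth}\label{sec:example}

For a $3$-manifold $M$, let $\beta(M)$ be the minimum of $b^-(X)$ over all compact simply connected smooth $4$-manifolds $X$ with $\partial X=M$.

\begin{lem}\label{lem:beta}
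The invariant $\beta$ has the following properties.
\begin{itemize}
\item[(1)] $\beta(S^3)=0$, $\beta(M\#N)\leq\beta(M)+\beta(N)$ and $|\beta(M)-\beta(N)|\leq d_\Z(M,N)$.
\item[(2)] $\beta(M)\leq\su(M)$.
\item[(3)] $\beta(\#_nP)\geq n$.
\end{itemize}
\end{lem}

\begin{proof}
For (1), use the $4$-ball and boundary connected sums, and note that attaching a $2$-handle preserves simple connectivity and raises $b^-$ by at most one.

The argument for (2) is taken from~\cite{DLME}. Let $M$ be surgery on a link with $k$ components. Expand each coefficient as $a_1-1/(a_2-1/(\cdots-1/a_l))$ with integers $a_j$, where $a_2,\dots,a_l\geq2$. Inverse slam dunks give an integer diagram of $M$ in which a chain of unknots with framings $a_2,\dots,a_l$ hangs on each component. These chains span a positive definite subspace of codimension $k$ in the second homology of the trace. So the trace has $b^-\leq k$.

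For (3), Theorem~\ref{thm:DLME} gives $q_3(S^3)=0$ and $q_3(\#_nP)=n$. Now remove a ball from a simply connected filling of $\#_nP$ and apply the inequality of that theorem.
\end{proof}

The Product Lemma connects $Y_{\phi^m}$ to $\#_mY_\phi$, but it uses $(m-1)g$ surgeries, which is more than the lower bound available for $\#_mY_\phi$. We get around this by choosing the action of $\phi$ on homology so that these surgeries do not contribute to $b^-$ at all.

\begin{prop}\label{prop:example}
For every $g\geq2$ there is a $\phi_0\in\Gamma_g$ such that $\beta(Y_{\phi_0^m})\geq m\lfloor g/2\rfloor$ for all $m\geq1$.
\end{prop}

\begin{proof}
Put $h=\lfloor g/2\rfloor$. Since $P$ has Heegaard genus two, there is a handlebody $H'$ on $F$ with $\langle H,H'\rangle=\#_hP$. Let $L$ and $L'$ be the kernels of the maps from $H_1(F;\Z)$ to $H_1(H;\Z)$ and $H_1(H';\Z)$. They are Lagrangian, and $H_1(F;\Z)=L\oplus L'$ because $\#_hP$ is a homology sphere. Let $a_i=[c_i]$ be the basis of $L$ given by the meridians of $H$. Fix a sign $\epsilon=\pm1$, to be chosen later, and let $b_1,\dots,b_g$ be the basis of $L'$ with $a_i\cdot b_j=\epsilon\,\delta_{ij}$. For either sign, the map
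\[
A(a_i)=b_i,\qquad A(b_i)=2b_i-a_i
\]
is symplectic and carries $L$ to $L'$. The stabilizer of $H$ in $\Gamma_g$ surjects onto the stabilizer of $L$ in $\Sp(2g,\Z)$~\cite{Bi75}. So we can correct any mapping class that carries $H$ to $H'$ by an element of this stabilizer, and obtain $\phi_0\in\Gamma_g$ with $\phi_0H=H'$ and $(\phi_0)_*=A$.

The handlebody $H_k=\phi_0^kH$ has meridians $\phi_0^k(c_i)$. Their homology classes
\[
v_{k,i}=A^ka_i=(1-k)a_i+kb_i
\]
satisfy
\begin{equation}\label{eq:v}
v_{k,i}\cdot v_{l,j}=\epsilon\,(l-k)\,\delta_{ij}\qquad\text{and}\qquad v_{k,i}=\frac{m-k}{m}\,v_{0,i}+\frac km\,v_{m,i}.
\end{equation}
The manifold $Y_{\phi_0^m}=H_0\cup(F\times[0,m])\cup H_m$ has first homology $(\Z/m)^g$, so it is a rational homology sphere. As in the proof of the Product Lemma, surgery with the surface framing on the knots
\[
K_{k,i}=\phi_0^k(c_i)\times k,\qquad 0<k<m,\quad 1\leq i\leq g,
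\]
yields $\#_m\langle H,H'\rangle=\#_{mh}P$. Let $W_m$ be the trace of this surgery, a cobordism from $Y_{\phi_0^m}$ to $\#_{mh}P$. Its rational intersection form is the matrix of rational linking numbers of the framed link.

We compute $\lk(K_{k,i},K_{l,j})$ for $k\leq l$. If $k=l$ we first push the second knot slightly upwards, which for $i=j$ is the push-off given by the framing. By the second identity in~\eqref{eq:v}, the knot $K_{k,i}$ bounds a rational $2$-chain with three parts. The first lies in $F\times k$. The second is $\frac{m-k}{m}$ times an annulus $c_i\times[0,k]$ capped off in $H_0$. The third is $\frac km$ times the annulus $\phi_0^m(c_i)\times[k,m]$ capped off in $H_m$. Only the third part meets the second knot. Hence
\[
\lk(K_{k,i},K_{l,j})=\kappa\,\frac km\,\big(v_{l,j}\cdot v_{m,i}\big)=\kappa\epsilon\,\frac{k(m-l)}{m}\,\delta_{ij},
\]
where the sign $\kappa$ depends only on orientation conventions. The symmetric matrix with entries $k(m-l)/m$ for $0<k\leq l<m$ is the inverse of the tridiagonal matrix with $2$ on the diagonal and $-1$ next to it. It is therefore positive definite. So we can choose $\epsilon$ such that $W_m$ is positive definite for every $m$.

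Now let $X$ be a simply connected filling of $Y_{\phi_0^m}$. Then $X\cup W_m$ is a simply connected filling of $\#_{mh}P$. The two pieces are glued along a rational homology sphere, so their intersection forms add over $\Q$. By Lemma~\ref{lem:beta}(3),
\[
b^-(X)=b^-(X\cup W_m)\geq mh.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pages}]
Let $\Sigma$ have genus $g$ and $r$ boundary components. If $g\leq1$, then $Y_{\hat\phi}$ is a rational surgery on the unknot for every $\phi\in\Mod(\Sigma)$. Lemma~\ref{lem:models} and Theorem~\ref{thm:EKO} then give $\cs(M_\phi,\xi_\phi)\leq r+6$. If $g\geq2$, choose $\phi$ with $\hat\phi=\phi_0$. Then $\su_\infty(\phi)\geq1$ by Propositions~\ref{prop:limit} and~\ref{prop:example} and Lemma~\ref{lem:beta}(2).
\end{proof}

\section{Quasimorphisms}\label{sec:quasi}

In this section we show that linear growth is always detected by a quasimorphism. We call a nonnegative invariant $\theta$ of oriented $3$-manifolds a \textbf{surgery cost} if
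\[
\theta(S^3)=0,\qquad\theta(M\#N)\leq\theta(M)+\theta(N),\qquad|\theta(M)-\theta(N)|\leq d_\Z(M,N).
\]
Examples are $\su$, $\su_\Z$ and $\beta$. Every surgery cost satisfies $\theta\leq\su_\Z$. As in Proposition~\ref{prop:limit}, the limit $\theta_\infty(\phi)=\lim_m\theta(Y_{\phi^m})/m$ exists and
\begin{equation}\label{eq:stable}
\theta_\infty(\phi)\leq\theta(Y_\phi)+g .
\end{equation}

\begin{thm}[Duality]\label{thm:duality}
Let $\theta$ be a surgery cost and let $\gamma\in\Gamma_g$. There is a homogeneous quasimorphism $f\colon\Gamma_g\to\R$ of defect at most $6g$ with $f\leq\theta_\infty$ everywhere and $f(\gamma)=\theta_\infty(\gamma)$.
\end{thm}

\begin{proof}
Let $V$ be the $\Q$-vector space with basis $\{[\phi]:\phi\in\Gamma_g\}$. For an expression $c=\sum_{i=1}^ka_i[\phi_i]$ with integer coefficients we put
\[
Z_m(c)=Y_{\phi_1^{a_1m}}\#\cdots\#Y_{\phi_k^{a_km}}\qquad\text{and}\qquad p(c)=\lim_{m\to\infty}\frac{\theta(Z_m(c))}{m}.
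\]
The limit exists because $\theta(Z_m(c))+kg$ is subadditive in $m$ by the Product Lemma. By the same lemma, merging two terms with the same $\phi_i$, or deleting a term with coefficient zero, moves $Z_m(c)$ by at most $g$ in the metric $d_\Z$. So $p(c)$ depends only on $c$ as an element of $V$. Concatenating expressions shows that $p(c+c')\leq p(c)+p(c')$. For an integer $l\geq1$ we have $Z_m(lc)=Z_{lm}(c)$ and thus $p(lc)=lp(c)$. Therefore $p$ extends to a nonnegative sublinear function on $V$, and $p([\phi])=\theta_\infty(\phi)$.

We claim that for all $\phi,\psi\in\Gamma_g$ and $l\in\Z$
\begin{equation}\label{eq:relations}
p\big(\pm([\phi^l]-l[\phi])\big)=0\qquad\text{and}\qquad p\big(\pm([\phi\psi]-[\psi]-[\phi])\big)\leq6g .
\end{equation}
Since $Z_m(-c)=-Z_m(c)$ and $\theta\leq\su_\Z$, it suffices to estimate $\su_\Z(Z_m(c))$ for one sign. In the first case $Z_m(c)=Y_{\phi^{lm}}\#Y_{\phi^{-lm}}$, which has $\su_\Z\leq2g$. In the second case
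\[
Z_m(c)=Y_{(\phi\psi)^m}\#Y_{\psi^{-m}}\#Y_{\phi^{-m}}
\]
is within distance $3(m-1)g$ of the connected sum of $m$ copies of $Y_{\phi\psi}\#Y_{\psi^{-1}}\#Y_{\phi^{-1}}$. Each copy is within distance $2g$ of $Y_1$, and hence within distance $3g$ of $S^3$. So $\su_\Z(Z_m(c))\leq6gm$, which proves~\eqref{eq:relations}.

On the line $\Q[\gamma]\subset V$, the linear function $t[\gamma]\mapsto t\,p([\gamma])$ is bounded above by $p$. The Hahn--Banach theorem, whose usual proof applies to real valued $\Q$-linear functions, extends it to a $\Q$-linear function $\ell\colon V\to\R$ with $\ell\leq p$. Put $f(\phi)=\ell([\phi])$. Then $f\leq\theta_\infty$, with equality at $\gamma$. By~\eqref{eq:relations}, $f$ is a homogeneous quasimorphism of defect at most $6g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Apply Theorem~\ref{thm:duality} to $\theta=\beta$ and to the element $\gamma=\phi_0$ of Proposition~\ref{prop:example}. Then $f(\phi_0)\geq\lfloor g/2\rfloor>0$.

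If $X$ is a simply connected filling of $Y_\phi$, then $f(\phi)\leq b^-(X)+g$ by~\eqref{eq:stable}. The manifold $-X$ fills $Y_{\phi^{-1}}$, so also $-f(\phi)=f(\phi^{-1})\leq b^+(X)+g$. This is~(1).

By Lemma~\ref{lem:beta}(2) we have $\pm f(\phi)\leq\beta_\infty(\phi^{\pm1})\leq\su_\infty(\phi^{\pm1})=\su_\infty(\phi)$. Together with Proposition~\ref{prop:limit} this gives~(2).

For (3), suppose that $f$ vanishes on the Torelli group $\mathcal I_g$. Let $\phi\in\Gamma_g$ and $\tau\in\mathcal I_g$. Since $(\phi\tau)^m\in\phi^m\mathcal I_g$, we get $m|f(\phi\tau)-f(\phi)|\leq6g$ for all $m\geq1$. So $f$ descends to a nonzero homogeneous quasimorphism on $\Gamma_g/\mathcal I_g=\Sp(2g,\Z)$. For $g\geq2$ this group is a lattice in a simple Lie group of higher rank. By Burger and Monod~\cite{BM02}, every homogeneous quasimorphism on such a lattice is zero, a contradiction.
\end{proof}

From now on $f$ denotes this quasimorphism. We evaluate it on random elements with the following special case of~\cite[Theorem~1.1]{BH11}.

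\begin{thm}[Bj\"orklund--Hartnick]\label{thm:BH}
Let $w_n$ be the random walk of an admissible measure on a group $G$, and let $f'$ be a nonzero homogeneous quasimorphism on $G$. Then $f'(w_n)/\sqrt n$ converges in distribution to a centered Gaussian with positive variance.
\end{thm}

In particular, $|f'(w_n)|$ tends to infinity in probability.

\begin{proof}[Proof of Corollary~\ref{cor:Auckly}]
For any $\phi\in\Gamma_g$, Theorem~\ref{thm:quasi}(2) and the Product Lemma give
\[
m|f(\phi)|=|f(\phi^m)|\leq\su(Y_{\phi^m})+g\leq\su(\#_mY_\phi)+mg .
\]
So it suffices that $|f(w_n\iota)|\geq g+1$. We have $|f(w_n\iota)|\geq|f(w_n)|-|f(\iota)|-6g$, and the claim follows from Theorems~\ref{thm:quasi}(3) and~\ref{thm:BH}.
\end{proof}

\section{Surgery numbers of cyclic covers}\label{sec:covers}

\subsection{Generic monodromies}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $f'=f$ if $G=\Gamma_g$, and let $f'(\phi)=f(\hat\phi)$ if $G=\Mod(\Sigma)$. This is a nonzero homogeneous quasimorphism on $G$, and $\su_\infty\geq|f'|$ by Theorem~\ref{thm:quasi}(2) and Proposition~\ref{prop:limit}. Choose $\delta>0$ such that the Gaussian of Theorem~\ref{thm:BH} gives mass less than $\varepsilon$ to $[-\delta,\delta]$. Then $\Prob(|f'(w_n)|\geq\delta\sqrt n)\geq1-\varepsilon$ for all large $n$. As $\varepsilon$ is arbitrary, $\Prob(\su_\infty(w_n)>0)$ tends to one.
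\end{proof}

\begin{rem}
The resulting bounds hold in every degree. By Proposition~\ref{prop:limit} and Lemma~\ref{lem:models} we have $\su(T_{\phi^m})\geq m\,\su_\infty(\phi)-2g-1$ for all $m\geq1$, and similarly in the other two models. The case $m=1$ is the lower bound of order $\sqrt n$ mentioned after Theorem~\ref{thm:random}.
\end{rem}

\subsection{Stein fillable homology spheres}

\begin{proof}[Proof of Theorem~\ref{thm:Stein}]
Let $B\in\Sp(2g,\Z)$ be the direct sum of $g$ copies of a matrix with characteristic polynomial $t^2-t+1$. It has order six. We first find a pseudo-Anosov element $\psi\in\Gamma_g$ with $\psi_*=B$ and $f(\psi)\neq0$.

Let $G\subset\Gamma_g$ be generated by a lift of $B$, an element of $\mathcal I_g$ on which $f$ is nonzero, and two independent pseudo-Anosov elements of $\mathcal I_g$. The action on homology maps $G$ onto $\langle B\rangle\cong\Z/6$. Consider the random walk of an admissible measure on $G$ whose support contains the identity. The probability that $w_n$ acts as $B$ tends to $1/6$. The probability that $f(w_n)\neq0$ tends to one by Theorem~\ref{thm:BH}. The probability that $w_n$ is pseudo-Anosov also tends to one, as it does for every random walk generating a non-elementary subgroup~\cite{Ma11}. So $\psi$ exists.

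Choose $\phi\in\Mod(\Sigma)$ with $\hat\phi=\psi$. It is a product of Dehn twists $\tau_c^{\pm1}$ along non-separating curves. The boundary twist $\tau_\partial$ is central, and by the chain relation each $\tau_\partial\tau_c^{-1}$ is a product of positive Dehn twists. Multiplying $\phi$ by a large power of $\tau_\partial$ does not change $\hat\phi$, so we may assume that $\phi$ is a product of positive Dehn twists. Then all $(M_{\phi^m},\xi_{\phi^m})$ are Stein fillable~\cite{Gi02}.

The group $H_1(M_{\phi^m};\Z)$ is the cokernel of $B^m-1$. If $m$ is prime to $6$, then $B^m=B^{\pm1}$ and $\det(B^m-1)=1$. So $M_{\phi^m}$ is a homology sphere.

Since $\Sigma$ has only one boundary component, an essential non-peripheral curve in $\Sigma$ stays essential after capping. Hence if $\phi$ were reducible or periodic up to free isotopy, $\psi$ would be too. So $\phi$ is pseudo-Anosov, and the complement $E$ of the binding in $M_\phi$ is hyperbolic~\cite{Th98}. By the hyperbolic Dehn filling theorem~\cite{Th80}, the orbifold $M_\phi$ with cone angle $2\pi/m$ along the binding is hyperbolic for large $m$, and its volume tends to $\vol(E)$. This orbifold is covered by $M_{\phi^m}$ with degree $m$. Therefore $M_{\phi^m}$ is hyperbolic for large $m$ and
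\[
\lim_{m\to\infty}\frac{\cs(M_{\phi^m},\xi_{\phi^m})}{\vol(M_{\phi^m})}=\frac{\su_\infty(\phi)}{\vol(E)}\geq\frac{|f(\psi)|}{\vol(E)}>0.\qedhere
\]
\end{proof}

\subsection{Open books on a given manifold}
Theorem~\ref{thm:every} follows from Theorem~\ref{thm:Stein} and the next result, which says that the set of stable surgery numbers of open books is the same for all $3$-manifolds.

\begin{prop}
Let $(\Sigma,\phi)$ be an open book and let $N$ be any $3$-manifold. Then $N$ has an open book $(\Sigma',\phi')$ with $\su_\infty(\phi')=\su_\infty(\phi)$.
\end{prop}

\begin{proof}
Choose a link $K_1\cup\dots\cup K_k\subset M_\phi$ on which an integer surgery yields $N$. By Alexander's theorem for open books~\cite{Pa11}, we may assume that the link misses the binding and is positively transverse to the pages. Remove tubular neighborhoods of the $K_i$ that are unions of disks in the pages, and call the result $X$. Let $\mu_i$ be the meridian of $K_i$ and let $\lambda_i$ be its surgery longitude. On the $i$-th boundary torus of $X$, the open book is a fibration over $S^1$ of degree $0$ on $\mu_i$ and of some degree $e_i\geq1$ on $\lambda_i$.

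We have $N=X\cup V_1\cup\dots\cup V_k$, where $V_i$ is a solid torus with meridian $\lambda_i$. Identify $V_i$ with $D^2\times S^1$ such that $\partial D^2$ represents $\lambda_i$ and the $S^1$-factor represents $\lambda_i+\mu_i$. Choose distinct points $z_1,\dots,z_{e_i}$ near the center of $D^2$. The circle valued map
\[
(z,t)\longmapsto e_it+\sum_{j=1}^{e_i}\arg(z-z_j)
\]
is an open book on $V_i$ with binding $\{z_1,\dots,z_{e_i}\}\times S^1$. On $\partial V_i$ it is a fibration of degree $e_i$ on $\lambda_i$ and of degree $0$ on $\mu_i$. Homotopic fibrations of a torus are isotopic, so these open books fit together with the one on $X$. We obtain an open book $(\Sigma',\phi')$ of $N$.

The $m$-fold branched cover $M_{(\phi')^m}$ is the union of the preimage $X_m$ of $X$ and the preimages $V_{i,m}$ of the $V_i$. Removing a neighborhood of the binding from $V_{i,m}$ leaves a circle bundle over a surface with boundary. This surface covers the disk with $e_i$ holes with degree $\gcd(m,e_i)$. So, as $m$ varies, these circle bundles lie in a finite set of diffeomorphism types.

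The manifold $X_m$ has at most $e=\sum_ie_i$ boundary tori. Apply the Cutting Lemma to each of them, using a lift of $\mu_i$ as the meridian. Filling $X_m$ along these slopes gives back $M_{\phi^m}$. So after at most $e$ surgeries $M_{(\phi')^m}$ becomes the connected sum of $M_{\phi^m}$, of $k$ closed Dehn fillings of manifolds from the finite set above, and of at most $e$ copies of $S^1\times S^2$. The closed Dehn fillings of a fixed manifold have bounded surgery number, because any two of them differ by rational surgery on the cores. Thus $|\su(M_{(\phi')^m})-\su(M_{\phi^m})|$ is bounded independently of $m$, and Theorem~\ref{thm:EKO} completes the proof.
\end{proof}

\section{Upper bounds for random manifolds}\label{sec:random}

We cut a random word into blocks of logarithmic length. By the Product Lemma the blocks may be rearranged freely, at the price of $g$ surgeries each. Almost every block then finds an inverse block to cancel against.

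\begin{proof}[Proof of Theorem~\ref{thm:random}]
Capping off sends an admissible measure on $\Mod(\Sigma)$ to an admissible measure on $\Gamma_g$ whose support is no larger. By Lemma~\ref{lem:models} and Theorem~\ref{thm:EKO} it is therefore enough to treat $G=\Gamma_g$ and $k_n=\su_\Z(Y_{w_n})$.

Put $C=g+\max_{x\in S}\su_\Z(Y_x)$. By the Product Lemma, a word $u$ of length $l\geq1$ in $S$ satisfies $\su_\Z(Y_u)\leq Cl$. Note that $|S|\geq2$, and for large $n$ set
\[
l=\left\lfloor\frac{\log n-5\log\log n}{\log|S|}\right\rfloor,\qquad m=\left\lfloor\frac nl\right\rfloor,\qquad\text{so that}\qquad|S|^l\leq\frac{n}{(\log n)^5}.
\]
Write $w_n=u_1\cdots u_mu'$, where the blocks $u_j$ are words of length $l$ and $u'$ is shorter. The blocks are independent and identically distributed, and
\[
\su_\Z(Y_{w_n})\leq\su_\Z(Y_{u_1}\#\cdots\#Y_{u_m})+gm+Cl .
\]

For a word $u=x_1\cdots x_l$ put $\bar u=x_l^{-1}\cdots x_1^{-1}$. Form as many disjoint pairs of blocks of the form $(u,\bar u)$ as possible, and let $R$ be the number of blocks that remain. There are at most $m/2$ pairs, and each contributes a summand with $\su_\Z\leq2g$ by the Product Lemma. Hence
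\begin{equation}\label{eq:blocks}
\su_\Z(Y_{w_n})\leq2gm+Cl(R+1).
\end{equation}
The first term is $(2g\log|S|+o(1))\,n/\log n$. It remains to show that almost surely $lR=o(n/\log n)$.

Let $N_u$ be the number of blocks equal to the word $u$, and let $p_u$ be the probability that a given block equals $u$. The measure is invariant under inversion, so $p_u=p_{\bar u}$. A word with $u=\bar u$ contributes at most one to $R$. An unordered pair $\{u,\bar u\}$ with $u\neq\bar u$ contributes $|N_u-N_{\bar u}|$. This difference is a sum of $m$ independent centered variables of variance $2p_u$, so $\Ex|N_u-N_{\bar u}|\leq\sqrt{2mp_u}$. The numbers $2p_u$, summed over the unordered pairs, add up to at most one. The Cauchy--Schwarz inequality thus gives
\[
\Ex R\leq|S|^l+\sqrt{m|S|^l},\qquad\text{and therefore}\qquad l\,\Ex R=O\big(n/(\log n)^2\big).
\]
Changing one block changes $R$ by at most $2$. By the bounded differences inequality~\cite{Mc89},
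\[
\Prob\big(R\geq\Ex R+m^{2/3}\big)\leq\exp\big(-m^{1/3}/2\big).
\]
The right-hand side is summable over $n$. By the Borel--Cantelli lemma, almost surely $lR\leq l\,\Ex R+lm^{2/3}$ for all large $n$. This is $o(n/\log n)$, and the theorem follows from~\eqref{eq:blocks}.
\end{proof}

\begin{rem}
The invariance of the measure under inversion cannot be dropped. Let $\nu$ be an admissible measure on $\Gamma_g$ with support $S$, and let each step be $\phi_0$ with probability $1-\eta$ and $\nu$-distributed with probability $\eta$. If $e$ of the first $n$ steps are of the second kind, then $w_n$ is a product of $e$ elements of $S$ and at most $e+1$ powers of $\phi_0$. Hence
\[
f(w_n)\geq(n-e)f(\phi_0)-e\max_S|f|-12ge .
\]
Almost surely $e/n\to\eta$. So for small $\eta$, Theorem~\ref{thm:quasi}(2) shows that $\su(Y_{w_n})$ grows linearly almost surely.
\end{rem}

\end{document}
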